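\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[numbers]{natbib}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}

\newcommand{\X}{\mathbf{X}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hbeta}{\hat\beta}
\newcommand{\hmu}{\hat\mu}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator*{\argmin}{argmin}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Cov}{Cov}
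\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}

\title{A converse to the oracle inequalities for the Lasso}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Oracle inequalities show that the Lasso predicts well when the target is close to a sparse vector that satisfies a compatibility condition. We prove that both requirements are necessary up to logarithmic factors, at every target, for every design matrix and for all tuning parameters.

First, the prediction risk of the Lasso is at least a constant times $(\log p)^{-1/2}$ times the risk of least-squares on the best subset of covariates, chosen by an oracle. As a consequence, up to an additive parametric term, best subset selection is never worse than the Lasso by more than a factor of order $\log p$. Both factors are optimal.

Second, the oracle inequality with a signed and weighted compatibility factor can be reversed. This determines the risk of the optimally tuned Lasso at every target by a deterministic formula, up to logarithmic factors. The lower bounds extend to data-driven tuning.
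\end{abstract}

\section{Introduction}

Consider the Gaussian linear model
\begin{equation}
  y=\X\beta^*+\eps,\qquad \eps\sim N(0,\sigma^2I_n).
\end{equation}
The matrix $\X\in\R^{n\times p}$ is deterministic, and its columns $x_1,\dots,x_p$ may have any lengths and any correlations. For $\lambda\in(0,\infty)^p$, the Lasso and its prediction risk are
\begin{equation}\label{lasso}
  \hbeta\in\argmin_{\beta\in\R^p}\ \|y-\X\beta\|^2+2\sum_{j=1}^p\lambda_j|\beta_j|,
  \qquad
  \cR(\lambda)=\E\|\X(\hbeta-\beta^*)\|^2 .
\end{equation}
The usual Lasso has equal $\lambda_j$. We allow $\lambda$ to depend on $\X$, $\sigma$ and even $\beta^*$.

Upper bounds on $\cR(\lambda)$ come as oracle inequalities \cite{BRT,DHL}. They apply when $\X\beta^*$ is close to a combination of few columns, and these columns satisfy a compatibility condition. Bellec \cite{Bellec17} proposed to complement them with \emph{optimistic} lower bounds, which concern a given estimator at a given target. For the Lasso on a general design, the bounds obtained there and in \cite{Bellec18,vdG} detect two causes of failure: the shrinkage of large coefficients, and a penalty that is too weak for the noise.

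These results leave open whether the Lasso can predict well for a reason that oracle inequalities miss. On a correlated design this is plausible. By averaging many similar columns, the Lasso might imitate Ridge regression, which can be accurate at targets that have no good sparse approximation. We show that this does not happen, beyond logarithmic factors.

Write $\mu^*=\X\beta^*$ and $L=\log(4ep)$. For $S\subset[p]=\{1,\dots,p\}$, let $\Pi_S$ be the orthogonal projection onto the span of $(x_j)_{j\in S}$. Our first result (Theorem~\ref{thm:subset}) is that, for all $\X$, $\beta^*$ and $\lambda$,
\begin{equation}\label{intro1}
  \cR(\lambda)\ \ge\ \frac{1}{13\sqrt L}\ \min_{S\subset[p]}\Big\{\|(I-\Pi_S)\mu^*\|^2+\sigma^2|S|\Big\}.
\end{equation}
The minimum is the risk of least-squares on the best subset of covariates, and the order $\sqrt L$ cannot be improved. The same theorem shows that best subset selection has risk at most $C(L\,\cR(\lambda)+\sigma^2)$ at every target.

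Our second result (Theorem~\ref{thm:oracle}) also accounts for compatibility. Let $\cO_\lambda(\tau)$ be the right hand side of the oracle inequality for the Lasso, in its form with signs and weights, when noise correlations are bounded at level $\tau$. It is a deterministic quantity, defined in \eqref{def-O}. Then
\begin{equation}\label{intro2}
  \frac{\cO_\lambda(\sigma/2)}{52L^2}\ \le\ \cR(\lambda)\ \le\ 2\,\cO_\lambda\big(\sigma\sqrt{2L}\big)+3\sigma^2 .
\end{equation}
The upper bound is essentially known and the lower bound is new. After optimizing the tuning parameter, the two sides agree up to powers of $L$.

Both proofs condition on the signs of $\hbeta$. Section~\ref{s:model} describes the conditional law, and Section~\ref{s:lower} derives two general lower bounds. Section~\ref{s:subset} applies them to prove \eqref{intro1}, and Section~\ref{s:compat} proves \eqref{intro2}. Section~\ref{s:data} treats data-driven tuning parameters. In all proofs we take $\sigma=1$, which is possible by scaling.

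\section{The Lasso given the selected model}\label{s:model}

Let $\hmu=\X\hbeta$, $\hat v=y-\hmu$ and
\[
  \cK=\{v\in\R^n:\ |x_j^Tv|\le\lambda_j\text{ for all }j\}.
\]
We say that $v$ \emph{certifies} $\beta$ if $v\in\cK$ and $x_j^Tv=\lambda_j\sign(\beta_j)$ for all $j\in\supp(\beta)$. By the optimality conditions, $\hbeta$ solves \eqref{lasso} if and only if $y-\X\hbeta$ certifies $\hbeta$. The residual $\hat v$ is the projection of $y$ onto $\cK$. Hence $\hat v$ and $\hmu$ are unique, and both are 1-Lipschitz functions of $y$.

\begin{lemma}\label{lem:cert}
If $w$ certifies $\beta$, then $\|\hmu-\mu^*\|^2\le\|\X\beta-\mu^*\|^2+\|\eps-w\|^2$.
\end{lemma}
\begin{proof}
For $v\in\cK$ and $b\in\R^p$ we have $v^T\X b\le\sum_j\lambda_j|b_j|$, with equality if $v$ certifies $b$. Hence $(\hat v-w)^T(\hmu-\X\beta)\ge0$. Substituting $\hat v=\eps-(\hmu-\mu^*)$ gives
\[
  \|\hmu-\mu^*\|^2+\|\hmu-\X\beta\|^2-\|\X\beta-\mu^*\|^2
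  \le 2(\eps-w)^T(\hmu-\X\beta)\le\|\eps-w\|^2+\|\hmu-\X\beta\|^2. \qedhere
\]
\end{proof}

\begin{assumption}\label{gp}
For every $v\in\cK$, the columns $x_j$ such that $|x_j^Tv|=\lambda_j$ are linearly independent.
\end{assumption}

For any $\X$, this holds for almost every $\lambda$. Appendix~\ref{s:perturb} shows that it suffices to prove the lower bounds in \eqref{intro1} and \eqref{intro2} in this case. Under Assumption~\ref{gp} the solution $\hbeta$ is unique. We call $\hat m=\sign(\hbeta)\in\{-1,0,1\}^p$ the selected model. The next proposition is the polyhedral description of Lee, Sun, Sun and Taylor \cite{LSST}.

\begin{proposition}\label{prop:cond}
Let Assumption~\ref{gp} hold, let $\P(\hat m=m)>0$ and let $S=\supp(m)$. Conditionally on $\hat m=m$:
\begin{enumerate}
\item[(i)] $\hbeta_S$ is a Gaussian vector with covariance $\sigma^2(\X_S^T\X_S)^{-1}$, restricted to the orthant with signs $m_S$;
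\item[(ii)] $\hat v=v_m+(I-\Pi_S)y$ for a deterministic vector $v_m$, and the law of $\hat v$ is log-concave.
\end{enumerate}
\end{proposition}
\begin{proof}
The columns of $\X_S$ are independent. Let $v_m$ be the vector in their span with $x_j^Tv_m=\lambda_jm_j$ for $j\in S$. By the optimality conditions, $\hat m=m$ if and only if
\[
  \Pi_Sy-v_m=\X_Sb\ \text{ for some $b$ with signs $m_S$},\qquad\text{and}\qquad v_m+(I-\Pi_S)y\in\cK .
\]
In that case $\hbeta_S=b$ and $\hat v=v_m+(I-\Pi_S)y$. The two conditions restrict the independent Gaussian vectors $\Pi_Sy$ and $(I-\Pi_S)y$ to convex sets.
\end{proof}

Conditioning on a model distorts the noise by an amount that is controlled by entropy. This principle is used in \cite{RZ} to bound selection bias. We need it in the following form.

\begin{lemma}\label{lem:gauss}
Let $\xi\sim N(0,I_d)$ and let $\Omega$ be an event of probability $e^{-\ell}$. Then
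\begin{enumerate}
\item[(i)] $\|\E[\xi\mid\Omega]\|^2\le2\ell$;
\item[(ii)] $\E[\|\xi\|^2\mid\Omega]\le4\ell+2d\log2$;
\item[(iii)] if $\det\Cov(\xi\mid\Omega)\le4^{-d}$, then $d\le4\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
Jensen's inequality gives $\E[f(\xi)\mid\Omega]\le\ell+\log\E e^{f(\xi)}$. For (i), take $f(\xi)=a^T\xi$ with $a=\E[\xi\mid\Omega]$. For (ii), take $f(\xi)=\|\xi\|^2/4$.

For (iii), let $\Sigma=\Cov(\xi\mid\Omega)$ and $g=(\det\Sigma)^{1/d}\le1/4$. The conditional law has density at most $e^\ell$ with respect to $N(0,I_d)$, so its Kullback--Leibler divergence from $N(0,I_d)$ is at most $\ell$. Since Gaussian laws maximize entropy for a given covariance, this divergence is at least
\[
  \tfrac12(\tr\Sigma-d-\log\det\Sigma)\ge\tfrac d2(g-1-\log g)\ge\tfrac d2(\log4-\tfrac34)\ge\tfrac d4. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:entropy}
Let $\hat m$ be a random element of $\{-1,0,1\}^p$ and let $\ell(m)=-\log\P(\hat m=m)$. If $k=\E|\supp(\hat m)|\ge1/2$, then $\E\,\ell(\hat m)\le kL$.
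\end{lemma}
\begin{proof}
We have $\sum_m(4p)^{-|\supp(m)|}=(1+1/(2p))^p\le e^{1/2}$. By Gibbs' inequality, $\E\,\ell(\hat m)\le1/2+k\log(4p)\le kL$.
\end{proof}

\section{Two optimistic lower bounds}\label{s:lower}

\subsection{On the size of the selected model}

The first bound says that selecting many covariates is costly, however strongly they are shrunk. It applies to all separable concave penalties, including the Lasso, SCAD, MCP and $\ell_q$ penalties with $0\le q\le1$.

\begin{theorem}\label{thm:size}
Let $h(\beta)=\sum_jh_j(|\beta_j|)$, where each $h_j$ is concave and nonnegative on $[0,\infty)$ with $h_j(0)=0$. Let $\hbeta$ be a global minimizer of $\|y-\X\beta\|^2+2h(\beta)$, measurable in $y$. Let $\cR=\E\|\X(\hbeta-\beta^*)\|^2$, and let $k$ be the expected rank of the columns indexed by $\supp(\hbeta)$. Then
\[
  \sigma^2k\le6L\,\cR\quad\text{if }k\ge1/2,\qquad\qquad\|\mu^*\|^2\le2\cR\quad\text{if }k<1/2 .
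\]
\end{theorem}

A lower bound in terms of the support size appears in \cite[Theorem 7.1]{LPGT}. It deteriorates with the largest eigenvalue of $\X^T\X$, whereas Theorem~\ref{thm:size} does not depend on the design. For the Lasso, the inequality \eqref{df} below is an equality, the degrees of freedom formula of \cite{ZHT,TT}.

\begin{proof}
Let $\hmu=\X\hbeta$. If $k<1/2$ then $\P(\hmu=0)>1/2$, which gives the second claim. Assume that $k\ge1/2$. Let $\hat S\subset\supp(\hbeta)$ index a basis of the span of the selected columns, chosen by a fixed rule. Let $\hat m$ be the sign vector of $\hbeta$ with the entries outside $\hat S$ set to zero. We first show that
\begin{equation}\label{df}
  k\le\E[\eps^T(\hmu-\mu^*)].
\end{equation}

The function $\varphi(y)=\max_\beta\{y^T\X\beta-\|\X\beta\|^2/2-h(\beta)\}$ is convex. It has subgradient $\hmu$ at $y$, and $\|\hmu\|\le2\|y\|$. Fix $y$. For $\delta\in\R^n$, let $b$ be supported in $\hat S$ with $\X b=\Pi_{\hat S}\delta$. If $\delta$ is small, concavity gives $h(\hbeta+b)+h(\hbeta-b)\le2h(\hbeta)$. Using $\hbeta\pm b$ in the maximum that defines $\varphi(y\pm\delta)$, we get
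\[
  \varphi(y+\delta)+\varphi(y-\delta)-2\varphi(y)\ge2\delta^T\X b-\|\X b\|^2=\|\Pi_{\hat S}\delta\|^2 .
\]
The left hand side is nonnegative for all $\delta$. Take $\delta=\eta\eps'$, with $\eps'$ an independent copy of $\eps$, and put $\Phi(s)=\E\varphi(\mu^*+s\eps)$. By Fatou's lemma,
\[
  k\le\lim_{\eta\to0}\frac{2\Phi(\sqrt{1+\eta^2})-2\Phi(1)}{\eta^2}=\Phi'(1)=\E[\eps^T\hmu].
\]
This is \eqref{df}.

Let $\hat P$ be the projection onto the span of $\mu^*$ and $(x_j)_{j\in\hat S}$. It is a function of $\hat m$, and its range contains $\hmu-\mu^*$. By Lemma~\ref{lem:gauss}(ii), applied to each value of $\hat m$, and Lemma~\ref{lem:entropy},
\[
  \E\|\hat P\eps\|^2\le4kL+2(k+1)\log2\le6kL .
\]
Here we used $k+1\le3k$ and $L\ge\log(4e)$. Now \eqref{df} and the Cauchy--Schwarz inequality give $k^2\le6kL\,\cR$.
\end{proof}

\subsection{On the variance of the Lasso}

Theorem~\ref{thm:size} loses a factor $L$ because selected coefficients can be very small. The next bound takes their size into account and loses only a constant. Define
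\begin{equation}\label{def-d}
  \hat B=\diag(\hbeta),\qquad\hat W=\hat B\X^T\X\hat B,\qquad\hat d=\tr\big[\hat W(\sigma^2I+\hat W)^{-1}\big].
\end{equation}

\begin{theorem}\label{thm:var}
Under Assumption~\ref{gp},
\[
  \Cov(\hbeta)\ \succeq\ \frac{\sigma^2}{4}\,\E\big[\hat B(\sigma^2I+\hat W)^{-1}\hat B\big].
\]
In particular, $\cR(\lambda)\ge\sigma^2\,\E[\hat d]/4$.
\end{theorem}

The statistic $\hat d$ is the number of degrees of freedom of a Ridge regression with prior variances $\hbeta_j^2$. The proof is an information inequality for a truncated Gaussian law. It uses a vector field that is tangent to the faces of the orthant, built from the Hessian of the logarithmic barrier of interior point methods.

\begin{proof}
Since $\Cov(\hbeta)\succeq\E\Cov(\hbeta\mid\hat m)$, it suffices to prove the inequality given $\hat m=m$. Let $S=\supp(m)$ and change the signs of the columns so that $m_S$ is positive. By Proposition~\ref{prop:cond}(i), $b=\hbeta_S$ has a density proportional to $e^{-U}$ on $(0,\infty)^S$, where $U$ is quadratic with Hessian $G=\X_S^T\X_S\succ0$. In the rest of this proof, expectations refer to this law. Put
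\[
  B=\diag(b),\qquad Q=(I+BGB)^{-1},\qquad A=BQB=(G+B^{-2})^{-1}.
\]
Fix $g\in\R^S$. We must show that $\Var(g^Tb)\ge\E[g^TAg]/4$.

Let $F(b)=A(b)g$ and let $J$ be its Jacobian matrix. The field $F$ is smooth on $\R^S$, its derivatives grow at most polynomially, and $F_j$ vanishes on $\{b_j=0\}$. For any field $\Psi$ with these three properties, integration by parts leaves no boundary term:
\begin{equation}\label{ibp}
  \E[\dv\Psi]=\E[\Psi^T\nabla U].
\end{equation}
Define $\zeta=F^T\nabla U-\dv F$. Taking $\Psi=fF$ in \eqref{ibp} gives $\E[f\zeta]=\E[F^T\nabla f]$. We use this with $f=1$, $f=g^Tb$ and $f=\zeta$:
\begin{gather}
  \E\zeta=0,\qquad\E[\zeta\,g^Tb]=\E[g^TAg],\label{score}\\
  \E\zeta^2=\E\big[F^TGF+(JF)^T\nabla U-F^T\nabla\dv F\big].\nonumber
\end{gather}
The field $JF$ also has the three properties. Indeed, on $\{b_j=0\}$ we have $F_j=0$ and $\partial_iF_j=0$ for $i\ne j$. Its divergence is $\tr(J^2)+F^T\nabla\dv F$. Hence \eqref{ibp} yields
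\[
  \E\zeta^2=\E\big[F^TGF+\tr(J^2)\big].
\]

Differentiating $A=(G+B^{-2})^{-1}$ gives $J_{ij}=2A_{ij}F_j/b_j^3$. Since $A_{ij}=b_ib_jQ_{ij}$,
\[
  \tr(J^2)=4\sum_{i,j}Q_{ij}^2\,\frac{F_i}{b_i}\,\frac{F_j}{b_j}
  \le4\sum_i\frac{F_i^2}{b_i^2}\sum_jQ_{ij}^2\le4F^TB^{-2}F,
\]
where the last step uses $0\preceq Q\preceq I$. Therefore
\[
  \E\zeta^2\le4\,\E[F^T(G+B^{-2})F]=4\,\E[g^TAg].
\]
Together with \eqref{score} and the Cauchy--Schwarz inequality, this gives $\Var(g^Tb)\ge\E[g^TAg]/4$. The last claim of the theorem follows from $\cR(\lambda)\ge\tr(\X^T\X\Cov(\hbeta))$.
\end{proof}

\section{Application to best subset selection}\label{s:subset}

\subsection{Sparse approximation is necessary}

For $t\ge1$, define
\[
  \cA(t)=\min_{S\subset[p]}\Big\{\|(I-\Pi_S)\mu^*\|^2+t\sigma^2|S|\Big\}.
\]

\begin{theorem}\label{thm:subset}
For every design $\X$, every target $\beta^*$, every $\lambda\in(0,\infty)^p$ and every $t\ge1$,
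\begin{equation}\label{main1}
  \cA(t)\le\big(4t+10\sqrt{tL}\big)\,\cR(\lambda).
\end{equation}
\end{theorem}

The choice $t=1$ gives \eqref{intro1}. The choice $t=L$ gives an inverse theorem of approximation. If the Lasso has risk $r\sigma^2$, then $\mu^*$ lies within squared distance $14Lr\sigma^2$ of a combination of at most $14r$ columns.

Best subset selection is the estimator $\Pi_{\tilde S}y$, where $\tilde S$ minimizes $\|y-\Pi_Sy\|^2+C_0\sigma^2L|S|$. If the numerical constant $C_0$ is large enough, its risk is at most a numerical constant times $\cA(L)+\sigma^2$, for all $\X$ and $\beta^*$ \cite{BM}. We deduce the following.

\begin{corollary}\label{cor:bss}
There is a numerical constant $C$ such that, for every design and every target,
\[
  \E\|\Pi_{\tilde S}y-\mu^*\|^2\le C\Big(L\inf_{\lambda\in(0,\infty)^p}\cR(\lambda)+\sigma^2\Big).
\]
\end{corollary}

Foster and George \cite{FG} showed that best subset selection loses a factor of order $\log p$ against least-squares on the true support. Corollary~\ref{cor:bss} says that it loses no more against all weighted Lassos, even with oracle weights. There is no such comparison in the other direction: on some designs the usual Lasso is worse by a power of $n$, for every tuning parameter \cite{DHL,ZWJ}.

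The relative merits of the two estimators have been studied by simulation in \cite{BKM,HTT}. For orthogonal designs, where the risks split over coordinates, they are compared in \cite{JLUFS}, and the necessity of sparsity is the subject of maxiset theory \cite{KP}. A recent paper \cite{Liu} gives tuning regimes in which a refinement of the Lasso improves on it. We know of no earlier comparison that holds at every target and for every design.

For general concave penalties, taking $S=\hat S$ in the proof of Theorem~\ref{thm:size} gives the weaker bound $\cA(t)\le(1+6tL)\cR$. To reach \eqref{main1}, we discard most of the selected columns. The next lemma combines volume sampling \cite{DRVW} with Maurey's random rounding \cite{Pisier}.

\begin{lemma}\label{lem:sparsify}
Let $z_1,\dots,z_k\in\R^n$ have Gram matrix $W$ and sum $z$. Let $d=\tr[W(I+W)^{-1}]$ and $q\in(0,1]$. There exist a random set $S\subset[k]$ and a random vector $\nu$ in the span of $(z_j)_{j\in S}$ such that
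\[
  \E|S|\le d+qk,\qquad\E\nu=z,\qquad\E\|\nu-z\|^2=(1/q-1)\,d .
\]
\end{lemma}
\begin{proof}
Let $W_T$ be the principal submatrix indexed by $T$, and let $P_T$ be the projection onto the span of $(z_j)_{j\in T}$. We have $\sum_Ts^{|T|}\det W_T=\det(I+sW)$. Draw $T$ with probability $\det W_T/\det(I+W)$. Differentiating at $s=1$ shows that $\E|T|=d$. For $j\notin T$ we have $\det W_{T\cup\{j\}}=\|(I-P_T)z_j\|^2\det W_T$, so that
\[
  \E\sum_j\|(I-P_T)z_j\|^2=\frac{\sum_T\sum_{j\notin T}\det W_{T\cup\{j\}}}{\det(I+W)}=\E|T|=d .
\]
Let $\delta_1,\dots,\delta_k$ be Bernoulli variables with parameter $q$, independent of each other and of $T$. Then $S=T\cup\{j:\delta_j=1\}$ and $\nu=P_Tz+q^{-1}\sum_j\delta_j(I-P_T)z_j$ have the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:subset}]
By Appendix~\ref{s:perturb}, we may suppose that Assumption~\ref{gp} holds. Let $k=\E|\supp(\hbeta)|$ and $\cR=\cR(\lambda)$. If $k<1/2$, Theorem~\ref{thm:size} gives $\cA(t)\le\|\mu^*\|^2\le2\cR$. Otherwise $k\le6L\cR$.

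For a fixed $y$, apply Lemma~\ref{lem:sparsify} to the vectors $\hbeta_jx_j$, $j\in\supp(\hbeta)$. Their sum is $\hmu$, and $d=\hat d$. We have $\cA(t)\le\|\nu-\mu^*\|^2+t|S|$. Averaging over $(S,\nu)$ gives
\[
  \cA(t)\le\|\hmu-\mu^*\|^2+(1/q-1+t)\,\hat d+tq\,|\supp(\hbeta)| .
\]
Now take the expectation in $y$. Since $\E\hat d\le4\cR$ by Theorem~\ref{thm:var}, we obtain $\cA(t)\le(4/q+4t+6tqL)\cR$. The choice $q=(tL)^{-1/2}$ completes the proof.
\end{proof}

\subsection{The logarithmic factors are optimal}

Let $\X=I_p$. Letting each $\lambda_j$ tend to $0$ or $\infty$ shows that $\inf_\lambda\cR(\lambda)\le\cA(1)$. No estimator has risk $o(\log p)(\cA(1)+\sigma^2)$ at all targets \cite{DJ}. So the factor $L$ in Corollary~\ref{cor:bss} is optimal, and no other estimator can reduce it. The same design with large coefficients and $\lambda\to0$ shows that the term of order $t$ in \eqref{main1} is needed. The term $\sqrt{tL}$ is needed because of correlated designs.

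\begin{proposition}\label{prop:sharp}
For every large enough $p$ there exist a design, a target and a Lasso with equal $\lambda_j$ such that
\[
  \cR(\lambda)\le17\sigma^2\sqrt{p/\log p}\qquad\text{and}\qquad\cA(t)\ge\sigma^2\sqrt{tp}\quad\text{for all }t\ge1 .
\]
For the same design and target, Ridge regression has risk at most $3\sigma^2$.
\end{proposition}

Thus averaging correlated columns does help the Lasso, by a factor of order $\sqrt{\log p}$. By \eqref{intro1} it cannot help more: in this example, every weighted Lasso has risk at least of order $\sigma^2\sqrt{p/\log p}$. The last claim shows that Theorem~\ref{thm:subset} has no analogue for Ridge regression.

\begin{proof}
Let $e_0,\dots,e_p$ be the canonical basis of $\R^{p+1}$. Set $a=\sqrt p$ and
\[
  x_j=Me_0+e_j,\qquad\beta^*_j=a/p,\qquad\lambda_j=\sqrt M ,
\]
where $M\ge1$ will tend to infinity with $p$ fixed.

\emph{Subsets.} If $|S|=k\ge1$, then $\|(I-\Pi_S)\mu^*\|^2$ tends to the minimum of $\|b-\beta^*\|^2$ over $b$ supported in $S$ with $\sum_jb_j=a$. This minimum is $p/k-1$. If $S$ is empty, the distance tends to infinity. Hence, for large $M$ and all $t\ge1$, $\cA(t)\ge\min_{k\ge1}(p/k-2+tk)\ge\sqrt{tp}$.

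\emph{The Lasso.} Fix $\eps$. Let $u_M$ be the unique solution of
\[
  \sum_{j=1}^p(y_j-u)_+=a+\frac{\eps_0}{M}-\frac{\sqrt M-u}{M^2},
\]
and set $\hbeta_j=(y_j-u_M)_+$. Then $\hat v_0=(\sqrt M-u_M)/M$ and $x_j^T\hat v=\sqrt M-(u_M-y_j)_+$. As $M\to\infty$, $u_M$ converges to a finite limit. So $\hat v$ certifies $\hbeta$ for large $M$, and $\hat v_0\to0$. Moreover $\hbeta\to b$, where $b_j=(\eps_j-u)_+$ and $u$ is determined by $\sum_jb_j=a$.

The vector $M^{-1/2}e_0$ certifies $\beta^*$, so $\|\hmu-\mu^*\|\le\|\eps\|+1$ by Lemma~\ref{lem:cert}. By dominated convergence,
\[
  \cR(\lambda)\to1+\E\|b-\beta^*\|^2=\E\|b\|^2 .
\]
Define $u_0$ by $p\,\E(\eps_1-u_0)_+=2a$. For large $p$ we have $u_0\ge\frac12\sqrt{\log p}$. The Gaussian tail satisfies $\E(\eps_1-u_0)_+^2\le(2/u_0)\E(\eps_1-u_0)_+$, so that $\E\sum_{j\ge1}(\eps_j-u_0)_+^2\le4a/u_0$. If $\sum_{j\ge1}(\eps_j-u_0)_+\ge a$, then $u\ge u_0$ and $\|b\|^2\le\sum_{j\ge1}(\eps_j-u_0)_+^2$. By Chebyshev's inequality this condition fails with probability at most $4/(au_0)$, and $\|b\|^2\le a^2$ always. Hence $\E\|b\|^2\le8a/u_0\le16\sqrt{p/\log p}$.

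\emph{Ridge regression.} The unit vector $\beta^*$ is an eigenvector of $\X^T\X$ with eigenvalue $1+pM^2$, and the other eigenvalues equal $1$. With the penalty $\sqrt p\,\|\beta\|^2$, the squared bias is at most $1/M^2$ and the variance is at most $2$.
\end{proof}

\section{On the compatibility constant at an arbitrary target}\label{s:compat}

For $T\subset[p]$, let $\omega_j(T)=\|(I-\Pi_T)x_j\|$. For $\tau\ge0$ and $\beta$ with $\supp(\beta)\subset T$, define
\[
  \Gamma_\tau(\beta,T)=\min\Big\{\|v\|:\ v\text{ certifies }\beta,\quad|x_j^Tv|+\tau\omega_j(T)\le\lambda_j\text{ for all }j\Big\},
\]
with $\min\emptyset=+\infty$. The oracle risk is
\begin{equation}\label{def-O}
  \cO_\lambda(\tau)=\inf_{(\beta,T):\ \supp(\beta)\subset T}\Big\{\|\X(\beta-\beta^*)\|^2+\sigma^2|T|+\Gamma_\tau(\beta,T)^2\Big\}.
\end{equation}

The third term is a compatibility term. Let $S=\supp(\beta)$. If $\tau\omega_j(T)\le\lambda_j$ for all $j$, convex duality gives
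\[
  \Gamma_\tau(\beta,T)=\sup_{u:\,\|\X u\|\le1}\Big\{\sum_{j\in S}\lambda_j\sign(\beta_j)u_j-\sum_{j\notin S}\big(\lambda_j-\tau\omega_j(T)\big)|u_j|\Big\}.
\]
In the normalization of \cite{Bellec17} we have $\lambda_j=\sqrt n\lambda_0$, and the compatibility constant is denoted by $\phi(S,c_0)$. The maximum of $\Gamma_0(\beta,S)$ over the signs of $\beta$ is then $\lambda_0\sqrt{|S|}/\phi(S,1)$. If $\|x_j\|\le\sqrt n$ for all $j$ and $\tau\le(1-1/c_0)\lambda_0$, then $\Gamma_\tau(\beta,S)\le\lambda_0\sqrt{|S|}/\phi(S,c_0)$.

\begin{theorem}\label{thm:oracle}
For every design $\X$, every target $\beta^*$ and every $\lambda\in(0,\infty)^p$,
\[
  \frac{\cO_\lambda(\sigma/2)}{52L^2}\ \le\ \cR(\lambda)\ \le\ 2\,\cO_\lambda\big(\sigma\sqrt{2L}\big)+3\sigma^2 .
\]
\end{theorem}

The upper bound is a variant of known results. The weights $\omega_j(T)$ are due to Dalalyan, Hebiri and Lederer \cite{DHL}, and signed compatibility terms are used in \cite{vdG,OvdG}. The content of the theorem is the lower bound: whenever the Lasso has small risk, some pair $(\beta,T)$ explains it.

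The lower bound of \cite{Bellec17} exhibits one bad target on each support, and differs from the upper bounds by the ratio $\phi(S,1)/\phi(S,c_0)$. Those of \cite{Bellec18,vdG} that involve compatibility constants require large nonzero coefficients. For Gaussian random designs, sharp rates for the estimation error are studied in \cite{LS}. Theorem~\ref{thm:oracle} needs no condition on the size or the number of the coefficients, or on the design. We do not claim that the power $L^2$ is optimal.

For a fixed $\lambda$, a single value of $\tau$ cannot serve on both sides. Take $\X=I_p$, $\beta^*=0$ and $\lambda_j=\lambda_0$. Then $\cO_\lambda(\tau)$ jumps from $0$ to $p\sigma^2$ when $\tau$ passes $\lambda_0$, while the risk decays like $p\sigma^2e^{-\lambda_0^2/(2\sigma^2)}$ up to polynomial factors in $\lambda_0/\sigma$. This difficulty disappears when the Lasso is tuned. Replacing $v$ by $av$ shows that $\cO_{a\lambda}(a\tau)\le a^2\cO_\lambda(\tau)$ for $a\ge1$. We use this with $a=2$ and with $a=\sqrt{2L}$.

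\begin{corollary}\label{cor:tuned}
Fix $\lambda\in(0,\infty)^p$ and let $\cO^*=\inf_{s>0}\cO_{s\lambda}(\sigma)$. For every design and every target,
\[
  \frac{\cO^*}{208L^2}\ \le\ \inf_{s>0}\cR(s\lambda)\ \le\ 4L\,\cO^*+3\sigma^2 .
\]
\end{corollary}

The lower bound is proved by construction. The vector $\beta$ is a realization of $\hbeta$, and its certificate is the average of the residual over all data that select the same model.

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
\emph{Lower bound.} By Appendix~\ref{s:perturb}, we may suppose that Assumption~\ref{gp} holds. Let $k=\E|\supp(\hbeta)|$ and $\cR=\cR(\lambda)$.

Suppose first that $k<1/2$. Then $\P(\hbeta=0)>1/2$, so $\P(|x_j^Ty|\le\lambda_j)>1/2$ for every $j$. For $x_j\ne0$, the density of $x_j^Ty$ is at most $(\sqrt{2\pi}\|x_j\|)^{-1}$. Hence $\lambda_j\ge\|x_j\|/2$ for all $j$, that is, $\Gamma_{1/2}(0,\emptyset)=0$. Therefore $\cO_\lambda(1/2)\le\|\mu^*\|^2\le2\cR$.

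Suppose now that $k\ge1/2$. Fix a model $m$ with probability $e^{-\ell(m)}>0$ and support $S$. Define
\[
  \bar v_m=\E[\hat v\mid\hat m=m],\qquad\Sigma=\Cov(\hat v\mid\hat m=m),\qquad s_j=(x_j^T\Sigma x_j)^{1/2}.
\]
The conditions that define a certificate are convex, so $\bar v_m$ certifies every vector with signs $m$. Since $\hat v=\eps-(\hmu-\mu^*)$, Lemma~\ref{lem:gauss}(i) gives
\begin{equation}\label{vnorm}
  \|\bar v_m\|^2\le4\ell(m)+2\,\E\big[\|\hmu-\mu^*\|^2\mid\hat m=m\big].
\end{equation}

Given $\hat m=m$, the variables $\lambda_j\pm x_j^T\hat v$ are nonnegative. By Proposition~\ref{prop:cond}(ii), each is constant or has a log-concave density. A nonnegative log-concave variable $Z$ satisfies $\E Z^2\le2(\E Z)^2$ \cite{KPB}, so its mean is at least its standard deviation. Thus
\begin{equation}\label{slack}
  |x_j^T\bar v_m|+s_j\le\lambda_j\qquad\text{for all }j .
\end{equation}

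Next we enlarge $S$. Start from $T=S$. As long as some $j$ satisfies $\omega_j(T)>2s_j$, add it to $T$. Let $j_1,\dots,j_r$ be the added indices and let $T_m$ be the final set. Then $\omega_j(T_m)\le2s_j$ for all $j$. By \eqref{slack},
\begin{equation}\label{gam}
  \Gamma_{1/2}(\beta,T_m)\le\|\bar v_m\|\qquad\text{for every $\beta$ with signs }m .
\end{equation}

We claim that $r\le4\ell(m)$. Let $r\ge1$ and let $Y$ be the matrix with columns $(I-\Pi_S)x_{j_i}$, $i\le r$. By Gram--Schmidt, $\det(Y^TY)$ is the product of the values of $\omega_{j_i}(T)^2$ at the times of addition. Hence $\det(Y^TY)>4^r\prod_is_{j_i}^2$. By Proposition~\ref{prop:cond}(ii), $\Sigma$ is the conditional covariance of $(I-\Pi_S)\eps$. So $Y^T\Sigma Y$ is the conditional covariance of $Y^T\eps$, and its diagonal entries are $s_{j_i}^2$. Hadamard's inequality gives $\det(Y^T\Sigma Y)\le\prod_is_{j_i}^2$. The vector $\xi=(Y^TY)^{-1/2}Y^T\eps$ has law $N(0,I_r)$, and
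\[
  \det\Cov(\xi\mid\hat m=m)=\frac{\det(Y^T\Sigma Y)}{\det(Y^TY)}\le4^{-r}.
\]
The claim follows from Lemma~\ref{lem:gauss}(iii).

For almost every $y$, we can use the pair $(\hbeta,T_{\hat m})$ in \eqref{def-O}. By \eqref{gam} and the claim,
\[
  \cO_\lambda(1/2)\le\|\hmu-\mu^*\|^2+|\supp(\hbeta)|+4\ell(\hat m)+\|\bar v_{\hat m}\|^2 .
\]
Take expectations and use \eqref{vnorm}, Lemma~\ref{lem:entropy} and Theorem~\ref{thm:size}:
\[
  \cO_\lambda(1/2)\le3\cR+k+8kL\le(3+6L+48L^2)\cR\le52L^2\cR .
\]

\emph{Upper bound.} Let $\tau=\sqrt{2L}$. Fix $(\beta,T)$ with $\Gamma_\tau(\beta,T)<\infty$, and let $v$ attain this minimum. Let $\Omega$ be the event that $|x_j^T(I-\Pi_T)\eps|\le\tau\omega_j(T)$ for all $j$. It has probability at least $1-pe^{-L}\ge1/2$, and it is independent of $\Pi_T\eps$. On $\Omega$, the vector $v+(I-\Pi_T)\eps$ certifies $\beta$. With $\hat r=\|\hmu-\mu^*\|$, Lemma~\ref{lem:cert} gives
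\[
  \E[\hat r^2\mid\Omega]\le\|\X\beta-\mu^*\|^2+\E\|\Pi_T\eps-v\|^2\le\|\X\beta-\mu^*\|^2+|T|+\|v\|^2 .
\]
Since $\hat r$ is 1-Lipschitz in $\eps$, the Gaussian Poincar\'e inequality gives $\Var(\hat r)\le1$. As $\P(\Omega)\ge1/2$, this implies $\E\hat r\le\E[\hat r\mid\Omega]+1$. Hence $\cR(\lambda)\le(\E\hat r)^2+1\le2\,\E[\hat r^2\mid\Omega]+3$.
\end{proof}

\section{Data-driven tuning parameters}\label{s:data}

In practice the level of the penalty is chosen from the data, for instance by cross-validation. Fix $\lambda\in(0,\infty)^p$, and let $\hmu_s$ be the fit of the Lasso with parameters $s\lambda$.

\begin{proposition}\label{prop:data}
For every random variable $\hat s>0$,
\[
  \inf_{s>0}\cR(s\lambda)\le2\,\E\|\hmu_{\hat s}-\mu^*\|^2+18\sigma^2L .
\]
\end{proposition}

The variable $\hat s$ may depend on $y$ and on $\beta^*$. Therefore Theorem~\ref{thm:subset} and the lower bound of Corollary~\ref{cor:tuned} hold for every tuning rule, with the risk replaced by the right hand side above.

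\begin{proof}
Projecting $y$ onto the span of the columns does not change the fits. So we may assume that $\X$ has rank $n\le p$. Then $\hat v_s=y-\hmu_s$ is the projection of $y$ onto $s\cK$. It is continuous in $s\in[0,\infty]$, with $\hat v_0=0$ and $\hat v_\infty=y$. Let $\hat r(s)=\|\hmu_s-\mu^*\|$ and $r_*^2=\inf_s\E\hat r(s)^2$. Taking $s=0$ shows that $r_*\le\sqrt p$. By the Poincar\'e inequality, $\E\hat r(s)\ge r_*-1$ for all $s$.

Let $s<s'$. The quantity $\sum_j\lambda_j|\hbeta_j|$ is nonincreasing in $s$, so the optimality conditions at $s$ give $\hat v_s^T(\hmu_s-\hmu_{s'})\ge0$. Since $\hat v_{s'}=\hat v_s+\hmu_s-\hmu_{s'}$,
\begin{equation}\label{path}
  \|\hmu_s-\hmu_{s'}\|^2\le\|\hat v_{s'}\|^2-\|\hat v_s\|^2 .
\end{equation}
In particular $g(s)=\E\|\hat v_s\|^2$ is nondecreasing. It is continuous with $g(0)=0$. Choose $0=s_0<\dots<s_N\le\infty$, with $N\le16p$, such that $g(s_{i+1})-g(s_i)\le1$ for $i<N$, and either $s_N=\infty$ or $g(s_N)=16p$. Put $s_{N+1}=\infty$, and let $f_i$ be the infimum of $\hat r(s)$ over $[s_i,s_{i+1}]$.

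For $i<N$, \eqref{path} gives $\E f_i\ge\E\hat r(s_i)-1\ge r_*-2$. If $s_N=\infty$, then $f_N=\|\mu^*\|\ge r_*$. Otherwise $f_N\ge\|\hat v_{s_N}\|-\|\eps\|$, and the Poincar\'e inequality gives $\E f_N\ge\sqrt{16p-1}-\sqrt p\ge r_*$. Each $f_i$ is 1-Lipschitz in $\eps$. By Gaussian concentration \cite[Theorem 5.5]{BLM},
\[
  \E\hat r(\hat s)\ge\E\min_if_i\ge r_*-2-\sqrt{2\log(16p+1)}\ge r_*-3\sqrt L. \qedhere
\]
\end{proof}

\appendix

\section{Perturbation of the tuning parameters}\label{s:perturb}

For each set $S$ of linearly dependent columns, fix a nontrivial relation $\sum_{j\in S}c_jx_j=0$. If $|x_j^Tv|=\lambda_j$ for all $j\in S$, then $\sum_{j\in S}\pm c_j\lambda_j=0$ for some choice of signs. So Assumption~\ref{gp} holds for all $\lambda$ outside a finite union of hyperplanes.

Given any $\lambda\in(0,\infty)^p$, take $\lambda^{(i)}\to\lambda$ satisfying the assumption. The corresponding polytopes satisfy $(1-\eta_i)\cK\subset\cK_i\subset(1+\eta_i)\cK$ with $\eta_i\to0$. The projections of $y$ onto $\cK_i$ have norm at most $\|y\|$. Any limit point lies in $\cK$ and is at least as close to $y$ as $\hat v$ is, so it equals $\hat v$. By dominated convergence, $\cR(\lambda^{(i)})\to\cR(\lambda)$. Since $\cA(t)$ does not depend on $\lambda$, this extends Theorem~\ref{thm:subset} to all $\lambda$.

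For Theorem~\ref{thm:oracle}, it remains to check that $\cO_\lambda(\tau)\le\liminf_i\cO_{\lambda^{(i)}}(\tau)$. Take nearly optimal pairs $(\beta^{(i)},T_i)$, with vectors $v_i$ that attain $\Gamma_\tau$. Pass to a subsequence that realizes the lower limit and along which $T_i=T$ and $\sign(\beta^{(i)})=m$ are constant. The vectors $v_i$ and $\X\beta^{(i)}$ are bounded. By Assumption~\ref{gp}, the columns indexed by $\supp(m)$ are independent, so $\beta^{(i)}$ is bounded as well. A limit point $(\beta,v)$ of $(\beta^{(i)},v_i)$ has $\supp(\beta)\subset T$ and satisfies the constraints that define $\Gamma_\tau(\beta,T)$ for $\lambda$. This proves the inequality.

\end{document}
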